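\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}{Definition}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ridge}{\operatorname{ridge}}

\begin{document}

\title{Random Walk in Decreasing Environment on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random walk on $\Z^d$ among conductances which are chosen in advance, decrease with time, and always lie in an interval $[1,K]$. We show that for large $K$ P\'olya's theorem can be reversed in every dimension $d\ge2$. On $\Z^2$ the walk can be transient, and can even escape as fast as $t^\alpha$ for any given $\alpha<1$. On $\Z^d$, $d\ge3$, it can be recurrent. Neither can happen when $K$ is close to $1$, or more generally when the conductance of each edge has small total variation in time. Thus, unlike increasing environments, decreasing environments have a phase transition in $K$.
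\end{abstract}

\section{Introduction}

Theseus is back in the labyrinth, which is now the whole grid $\Z^2$, and Daedalus has given up digging. He may only make passages narrower, on a schedule written before Theseus enters, and no passage may shrink below a fixed fraction of its original width. At every moment the labyrinth is recurrent. Can Daedalus nevertheless carry his randomly walking guest off to infinity? And in a three dimensional labyrinth, can he keep him from getting away? We shall see that he can do both if the fraction is small, and neither if it is close to one.

These are questions about \emph{Random Walk in Changing Environment} (RWCE), introduced by Amir, Benjamini, Gurel-Gurevich and Kozma \cite{ABGK}. They proved recurrence and transience criteria for monotone environments on the line and on trees, and constructed a transient monotone RWCE on $\Z^2$ with conductances in $[1,2]$. That example is \emph{adaptive}: the environment watches the walk. They conjectured that their criteria hold on every graph if it does not. Li and Park \cite{LP} recently proved this for increasing environments and disproved it, on networks built for the purpose, for decreasing ones. We show that both decreasing cases fail already on the lattice, with conductances bounded above and below.

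\begin{theorem}\label{thm:plane}
For every $\alpha<1$ there are $K<\infty$ and a deterministic decreasing environment on $\Z^2$, with conductances in $[1,K]$, in which almost surely the first coordinate of $X_t$ exceeds $t^\alpha$ for all large $t$. In particular the walk can be transient.
\end{theorem}

\begin{theorem}\label{thm:space}
For every $d\ge3$ there are $K<\infty$ and a deterministic decreasing environment on $\Z^d$, with conductances in $[1,K]$, in which the walk almost surely visits every vertex infinitely often.
\end{theorem}

It is natural to ask for such examples with every $K>1$. They do not exist.

\begin{theorem}\label{thm:small}
For every $d\ge2$ there is $\theta>0$ with the following property. If a deterministic environment on $\Z^d$, monotone or not, satisfies
\begin{equation}\label{eq:var}
|C_0(e)-1|+\sum_{t\ge0}|C_{t+1}(e)-C_t(e)|\le\theta\qquad\text{for every edge }e,
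\end{equation}
then the walk is recurrent if $d=2$ and transient if $d\ge3$.
\end{theorem}

So for each $d\ge2$ there is a critical ratio $K_d$, with $1<K_d<\infty$: P\'olya's theorem holds for all deterministic decreasing environments with values in $[1,K]$ when $K<K_d$, and fails for some when $K>K_d$. We do not determine $K_d$. There is no such transition for $d=1$, by \cite[Section 4]{ABGK}, or for increasing environments, by \cite{LP}.

\medskip
\textbf{Related works:} The closest results are the two counterexamples of Li and Park \cite{LP}. Their recurrent example adds long edges of high conductance to a biased walk on $\Z$, and no bound on the ratio of initial to final conductances is asserted for it. Their other example has bounded ratio, lives on a network modelled on the half-line, and escapes with probability close to one. Moumeni \cite{Mou} gave a second proof of their positive results, which also settle a conjecture of Dembo, Huang and Sidoravicius \cite{DHS}. Heat kernel bounds are known when the reversing measure is constant in time \cite{DD} or increasing \cite{DHMP,DHZ}. Huang and Kumagai \cite{HK} showed that they can fail for oscillating conductances, and expected monotone uniformly elliptic environments to preserve recurrence and transience. Theorems \ref{thm:plane} and \ref{thm:space} disprove this. Earlier perturbative results \cite{DHZ,PR} restrict the rate of change of the environment as a whole, whereas \eqref{eq:var} restricts each edge separately.

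Several ideas below are borrowed. A front of decreasing conductances is used to push the walk in \cite[Example 4.5]{ABGK} and in \cite{LP}. On the lattice such a front keeps losing the walk, and we repair the losses on all scales, in the spirit of hierarchical error correction \cite{Gacs}. The curve in Section \ref{sec:space} is a snowflake of the kind constructed by Assouad \cite{As}. The proof of Theorem \ref{thm:small} combines perturbation in the manner of Meyers \cite{Mey} with fractional time derivatives, a device which goes back at least to Kaplan \cite{Kap}.

\medskip
\textbf{Structure of the paper:} Section \ref{sec:defs} contains the definitions and Section \ref{sec:hills} the estimates common to both constructions. Sections \ref{sec:plane}, \ref{sec:space} and \ref{sec:small} prove the three theorems. They are independent of each other, and each has its own notation. Section \ref{sec:open} lists some questions.

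\section{Definitions}\label{sec:defs}

\begin{definition}
An \emph{environment} is a deterministic sequence of positive functions $C_t$, $t\ge0$, on the edges of $\Z^d$. It is \emph{decreasing} if $C_{t+1}\le C_t$. The walk moves from $X_t=x$ to a neighbour $y$ with probability proportional to $C_t(x,y)$. As in \cite{ABGK}, it is \emph{recurrent} (\emph{transient}) if almost surely every vertex is visited infinitely (finitely) often.
\end{definition}

Write $Pf(x)$ for the average of $f$ over the neighbours of $x$, and SRW for simple random walk. Our examples have the form of Doob transforms. They depend on two small parameters $0<\epsilon<\eta<1$.

\begin{definition}
A \emph{landscape} is a sequence of functions $g_t:\Z^d\to[0,1]$, nonincreasing in $t$. Its environment is
\[
C_t(x,y)=h_{t+1}(x)h_{t+1}(y),\qquad h_t=\max(\epsilon,g_t).
\]
The walk \emph{falls} at time $t$ if $g_t(X_t)\le\epsilon$, and is \emph{held} at time $t$ if $g_t(X_t)\ge\eta$.
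\end{definition}

This environment is decreasing, with values in $[\epsilon^2,1]$, and we may multiply it by a constant without affecting the walk. The step from $x$ to $y$ has probability $h_{t+1}(y)/(2dPh_{t+1}(x))$, so
\begin{equation}\label{eq:doob}
\E\big[1/h_{t+1}(X_{t+1})\,\big|\,X_t=x\big]=1/Ph_{t+1}(x).
\end{equation}

\begin{definition}
The \emph{hill} with centre $z\in\R^d$ and radius $\ell$ is the function $\varphi_{z,\ell}(x)=(1-|x-z|^2/\ell^2)_+^2$. A landscape is \emph{$(r,\Lambda)$-regular} at $(t,x)$ if
\begin{align}
\big|\sqrt{g_{t+1}(y)}-\sqrt{g_t(x)}\big|&\le\Lambda/r&&\text{for all }y\sim x,\label{eq:R1}\\
Pg_{t+1}(x)&\ge g_t(x)+\big(\Lambda^{-1}-\Lambda g_t(x)\big)/r^2&&\text{if }g_t(x)>\epsilon.\label{eq:R2}
\end{align}
\end{definition}

The letters $c,C$ without a time index denote positive constants, which may always depend on $d$. We omit the rounding of long time intervals to integers.

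\section{Walking on hills}\label{sec:hills}

Throughout this section $r$ is large in terms of $\epsilon$ and the parameters $L,\Lambda,M$ below. The constants do not depend on $\epsilon$ or $\eta$. First, slowly moving hills are regular.

\begin{lem}\label{lem:regular}
Suppose that on $x$ and its neighbours $g_t$ is a supremum of hills with radii in $[r/L,Lr]$, and that each of these hills $\varphi_{z,\ell}$ has a successor $\varphi_{z',\ell'}\le g_{t+1}$ with $|z-z'|+|\ell-\ell'|\le L/r$. Then $g$ is $(r,\Lambda)$-regular at $(t,x)$, where $\Lambda$ depends only on $L$ and $d$.
\end{lem}

\begin{proof}
The square root of such a hill is $2L/r$-Lipschitz and differs by $O(r^{-2})$ from that of its successor. Since $g_{t+1}\le g_t$, this gives \eqref{eq:R1}. Suppose $q=1-|x-z|^2/\ell^2>\sqrt\epsilon$. On the neighbours $y$ of $x$ the function $1-|y-z'|^2/\ell'^2$ is positive, with mean $q+O(r^{-2})$ and variance $4(1-q)/(d\ell^2)+O(r^{-4})$. Hence
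\[
Pg_{t+1}(x)\ge q^2+(c-Cq)/r^2\ge q^2+(c/2-C'q^2)/r^2.
\]
Letting $q^2$ approach $g_t(x)$ gives \eqref{eq:R2}.
\end{proof}

The next lemma says that hills retain the walk, and that a walk which has not been caught by one is close to SRW.

\begin{lem}\label{lem:hills}
Let $X_0=x$, let $\zeta$ be the first time the walk falls, and let $\sigma$ be a stopping time such that $g$ is $(r,\Lambda)$-regular at $(t,X_t)$ for all $t<\sigma$. The following hold for $n\ge1$, with $C=C(\Lambda)$.
\begin{enumerate}
\item[(a)] $\P(\zeta\le n\wedge\sigma)\le e^{Cn/r^2}\epsilon/g_0(x)$.
\item[(b)] $\E[1/g_n(X_n);\,n<\zeta,\ n\le\sigma]\le C(1+r^2/n)$.
\item[(c)] $\E\max_{t\le n\wedge\zeta\wedge\sigma}|X_t-x|\le C(r+n/r)$.
\item[(d)] Let $n\le Mr^2$, and let $p_0=x,p_1,\dots,p_n\in\R^d$ satisfy $|p_{t+1}-p_t|\le M/r$ and $g_t\ge1/M$ on $B(p_t,r/M)$. With probability at least $c(\Lambda,M)$ we have $|X_t-p_t|<r/M$ for all $t\le n\wedge\sigma$.
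\item[(e)] Let $\eta\le1/(2\Lambda^2)$ and let $\tau$ be the first time the walk is held. It can be coupled with an SRW $S$ started at $x$ so that $\E\sup_{t\le\tau\wedge\sigma}|X_t-S_t|\le Cr\sqrt\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{eq:doob} and \eqref{eq:R2}, the process $(1-\Lambda/r^2)^t/h_t(X_t)$ stopped at $\zeta\wedge\sigma$ is a supermartingale, and $h_\zeta(X_\zeta)=\epsilon$.

(b) Call the expectation $m_n$. The function $\Psi(V)=V/(1-\Lambda/r^2+V/(\Lambda r^2))$ is increasing, concave and vanishes at $0$. So \eqref{eq:doob}, \eqref{eq:R2} and Jensen's inequality give $m_{n+1}\le\Psi(m_n)$, that is,
\[
1/m_{n+1}\ge(1-\Lambda/r^2)/m_n+1/(\Lambda r^2).
\]
Hence $1/m_n\ge\Lambda^{-2}(1-(1-\Lambda/r^2)^n)$.

(c) At a regular point $(t,x)$, \eqref{eq:R1} gives
\begin{equation}\label{eq:ratio}
|h_{t+1}(y)/h_t(x)-1|\le C/\big(r\sqrt{h_t(x)}\big),\qquad y\sim x.
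\end{equation}
The same bound therefore holds for the total variation distance $\Delta_t$ between the law of the next step and the uniform law, and for the drift. By (b), the expected sum of the absolute values of the drifts is at most $1+Cr^{-1}\sum_{t=1}^n(1+r/\sqrt t)$. The martingale part contributes $C\sqrt n$, by Doob's inequality.

(d) Let $\mathbb Q$ be the law of SRW and $E$ the set of stopped paths in question. By Donsker's theorem $\mathbb Q(E)\ge c(M)$. By Cauchy--Schwarz,
\[
\mathbb Q(E)^2\le\P(E)\sum_{\omega\in E}\mathbb Q(\omega)^2/\P(\omega).
\]
For a single step the corresponding sum is $Ph_{t+1}\cdot P(1/h_{t+1})$, which is at most $1+CM/r^2$ by \eqref{eq:ratio}. So the sum over $E$ is at most $e^{CM^2}$.

(e) For $t<\tau\wedge\sigma$ let $I_t$ be the conditional expectation of the next increment of $\sqrt{h_t(X_t)}$. By \eqref{eq:doob} and Jensen's inequality, $I_t\ge\sqrt{Ph_{t+1}}-\sqrt{h_t}$, evaluated at $X_t$. If $g_t>\epsilon$, then \eqref{eq:R2} gives $I_t\ge c/(r^2\sqrt{h_t})$, and so $\Delta_t\le CrI_t$. If $g_t\le\epsilon$, then $h_t=\epsilon$ is the smallest possible value of $h$, and using \eqref{eq:ratio},
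\[
\Delta_t\le(Ph_{t+1}-\epsilon)/\epsilon\le3I_t/\sqrt\epsilon\le rI_t.
\]
Optional stopping gives $\E\sum_{t<\tau\wedge\sigma}I_t\le2\sqrt\eta$. Now couple the steps of the two walks optimally, one at a time.
\end{proof}

We shall often use (a) and (b) in the following form, for $n\ge r^2/2$.
\begin{quote}
$(*)$ If the walk is held at time $0$, then except with probability $C\eta+e^{Cn/r^2}\epsilon/\eta$ it does not fall by time $n\wedge\sigma$, and is held at time $n$ if $n\le\sigma$.
\end{quote}

\section{RWCE on $\Z^2$}\label{sec:plane}

We build conveyors which carry the walk to the right. A large conveyor consists of many small ones placed end to end. Each of these is flanked by two more, which collect the walk if it is dropped. Thus it usually takes two failures to lose the walk.

Points of the plane are written $(x,y)$, and $X_t=(X^1_t,X^2_t)$. For $F\subset\R^2$ put $[F]_w=\sup_{z\in F}\varphi_{z,w}$, and let
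\[
\ridge(p,w)=\big[\{x\ge p,\ |y|\le w\}\big]_w.
\]
The next definition involves an integer $B$ and a number $\delta>0$, besides $\eta$ and $\epsilon$.

\begin{definition}
For positive integers $w,L$, a \emph{$(w,L)$-conveyor} is a landscape $g_0,\dots,g_T$, with $T=Bw^2$, such that
\begin{enumerate}
\item $g_0=\ridge(0,w)$, $g_T=\ridge(L,w)$, and each $g_t$ is nondecreasing in $x$;
\item from every starting point at which it is held, the walk has probability at least $1-\delta$ to stay in $\{|y|\le2w\}$ up to time $T$ and be held at time $T$.
\end{enumerate}
\end{definition}

Fix a multiple $A\ge100$ of $10$, and let $N=A^2/10$. We shall take $B$ large, then $\eta$ small, then $\epsilon$ small, and then an integer $w_0$ large. By $o(1)$ we mean a quantity which these choices make arbitrarily small, uniformly in $w\ge w_0$, in $L$ and in the starting point.

\begin{prop}\label{prop:conveyor}
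There is $\delta=\delta(A)\le1/4$ such that, with the parameters so chosen, for every $k\ge0$ there is an $(A^kw_0,L_k)$-conveyor with $L_k\ge N^k$.
\end{prop}

\begin{proof}
For $k=0$ use $\ridge(p,w_0)$, with $p$ moving linearly from $0$ to $w_0$, and apply $(*)$. Given a $(w,L)$-conveyor, we construct a $(W,L')$-conveyor, where
\[
W=Aw,\qquad b=Bw,\qquad L'=N(L+7b)+4b.
\]

\emph{The construction.} For $p,s\le q$ let
\[
F(p,q,s)=\{x\ge p,\ |y|\le w\}\cup\{x\ge q,\ |y|\le11w\}\cup\{x\ge s,\ 9w\le|y|\le11w\}.
\]
This is a middle lane and two outer lanes, which join at $x=q$. From now on $q=L+5b$. A \emph{cycle} starts from $[F(-2b,0,0)]_w$ and has the following stages. All parameters move linearly in time.
\begin{center}
\begin{tabular}{clll}
Stage&Action&Set at the end&Duration\\\hline
1&wait&$F(-2b,0,0)$&$w^2$\\
2&remove $\{x<q,\ ||y|-5w|<u\}$, $u:0\to4w$&$F(-2b,q,0)$&$w^2$\\
3&shorten the middle lane&$F(b,q,0)$&$w^2$\\
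4&run the conveyor on the middle lane&$F(L+b,q,0)$&$Bw^2$\\
5&wait&$F(L+b,q,0)$&$(B+1)w^2$\\
6&run the conveyor on both outer lanes&$F(L+b,q,L)$&$Bw^2$\\
7&shorten all three lanes&$F(q,q,q)$&$w^2$\\
8&remove $\{x<q+2b,\ |y|>u\}$, $u:11w\to w$&$F(q,q+2b,q+2b)$&$w^2$
\end{tabular}
\end{center}
In stages 4 and 6 the landscape is the maximum of its value at the end of the stage and the given conveyor, translated by $(b,0)$ and by $(0,\pm10w)$ respectively. In the other stages it is $[F]_w$ for the current set $F$. A cycle ends with its initial landscape shifted by $L+7b$.

The new conveyor begins with $[\{x\ge0,|y|\le u\}]_\ell$, where $(u,\ell)$ moves from $(W,W)$ to $(11w,w)$ in $W^2$ steps. It then performs stage 8 with $0$ in place of $q$, followed by $N$ cycles, shifted by $2b+i(L+7b)$ for $0\le i<N$. Next, all three parameters of $F$ move to $L'$ in $w^2$ steps. Each cycle takes at most $4Bw^2$ steps, so fewer than $BW^2/2$ have been used, and we wait until time $BW^2$. Throughout, we take the maximum with the fixed function $\ridge(L',W)$.

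Property 1 holds because the sets decrease in time and are closed under shifts to the right. It remains to prove property 2.

\emph{Horizontal motion.} Since $g_t$ is nondecreasing in $x$, the process $X^1$ is a martingale with bounded increments plus a nondecreasing process. Except with probability $CA^2/B=o(1)$, the martingale oscillates by less than $b/10$ during the $BW^2$ steps. We discard the exceptional event. Then:
\begin{enumerate}
\item[(H1)] $X^1$ never drops by $b/10$ below an earlier value.
\item[(H2)] $X^1$ does not cross an interval of length $b/2$ during a period in which the landscape is independent of $x$ over that interval.
\end{enumerate}
In the coordinates of a given cycle, (H2) applies to $[-3b/2,-b]$ from time $0$ to the end of stage 2 of that cycle. It applies to $[L+3b,L+4b]$ from time $0$ to the end of stage 6.

\emph{How the walk can be lost.} Say the walk is \emph{lost} if it leaves $\{|y|\le2W\}$, or is not held at the end of some stage other than a stage 4. Here the initial and final phases count as stages. The number of stages depends only on $A$. Outside stages 4 and 6 the landscape is everywhere $(w,\Lambda)$-regular, with $\Lambda=\Lambda(A,B)$. By $(*)$, a walk held at the start of such a stage does not fall and is held at its end, up to probability $o(1)$.

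Consider a walk held at the start of stage 4 or 6, and put $f=L+b$ or $f=L$ respectively. Call it \emph{exposed} if it is within $2w$ of the axis of a lane being run and has $X^1\le f+b/2$. The stage alters the landscape only within $2w$ of these axes and to the left of $f$. To the left of $q-w$ the lanes are separated by zeros of $g$. By (H1), a walk which is not exposed cannot come near the altered region without falling, so $(*)$ applies to it too. An exposed walk stays to the left of $L+4b$, by (H2), and there its lane looks exactly like the given conveyor. Hence, with probability at least $1-\delta-o(1)$, it stays on its lane and is held at the end.

Even a failure in stage 4 loses the walk only with probability $o(1)$. Indeed, an exposed walk starts that stage with $X^1>b-w$, so it stays in $\{x>0\}$, where $g=1$ on the lines $|y|=9w$. If it reaches these lines during stage 4, then $(*)$ applies as above, from that moment to the end of stage 5. Otherwise it starts stage 5 between the lines. SRW leaves $\{|y|\le10w\}$ within $Bw^2$ steps with probability $1-o(1)$. So by Lemma \ref{lem:hills}(e) our walk is held at some time during these steps, up to probability $o(1)$, and $(*)$ applies from then on.

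Let $E_i'$ be the event that the walk, not yet lost, is exposed in stage 6 of cycle $i$. We have shown that it is lost with probability at most $\delta\sum_i\P(E_i')+o(1)$. Let $E_i$ be the event that the walk, not yet lost, starts stage 4 of cycle $i$ on an outer lane with $X^1\le L+b$. If $E_i'$ occurs and $E_i$ does not, then by (H1) the walk was exposed in stage 4. Moreover that run failed, since success leaves it to the right of $L+b-w$. Therefore
\begin{equation}\label{eq:lost}
\P(\text{lost})\le\delta\sum_i\P(E_i)+N\delta^2+o(1).
\end{equation}

\emph{The events $E_i$.} Let $x_0$ be the value of $X^1_0$ in the coordinates of cycle $i$. If $x_0>L+2b$, then (H1) excludes $E_i$. Suppose $x_0\le L+2b$. By (H2) the walk stays to the left of $L+4b$ through stage 3. So if it is on the middle lane at the end of stage 2, it cannot reach an outer lane during stage 3 without falling. If $x_0<-3b/2$, then by (H2) it ends stage 2 to the left of $-b$, where only the middle lane exists. In this case $\P(E_i)=o(1)$.

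There remains at most one $i$, for which $-3b/2\le x_0\le L+2b$. In stages 1 and 2 the regularity constant depends only on $A$. By Lemma \ref{lem:hills}(a),(b), a walk held at the start of stage 1 has $g\ge\eta_1$ halfway through it with probability at least $1/2$, where $\eta_1=\eta_1(A)>0$. From there apply Lemma \ref{lem:hills}(d) to the following path. In the rest of stage 1 it goes to the nearest point of $F(-2b,0,0)$ and then vertically to the $x$-axis. In stage 2 it stands still. We find that the walk ends stage 2 on the middle lane with probability at least $c_0>0$, where $c_0$ depends only on $A$.

Thus $\sum_i\P(E_i)\le1-c_0+o(1)$. With $\delta=c_0/(2N)$, the right side of \eqref{eq:lost} is at most $(1-c_0/2)\delta+o(1)\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Choose $A$ so that $\alpha'=\log N/\log A^2$ exceeds both $\alpha$ and $2/3$. Put $w_k=A^kw_0$ and $T_k=Bw_k^2$, so that $L_k\ge cT_k^{\alpha'}$. Take two copies of the $k$-th conveyor, translated by $(-\lfloor L_k/2\rfloor,\pm5w_k)$. Keep them in their initial state until time $T_k$, run them until time $2T_k$, and then replace them by $0$. Different copies occupy separated horizontal strips, and our landscape is the maximum of them all. It is nondecreasing in $x$. By Azuma's inequality for the martingale part of $X^1$, almost surely for all large $t$,
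\begin{equation}\label{eq:noback}
X^1_{s'}\ge X^1_s-t^{2/3}\qquad\text{for all }s\le s'\le t.
\end{equation}

Let $\tau_k$ be the minimum of $2T_k$ and the first time that $|X^2|\ge5w_{k+1}$. Call $k$ \emph{good} if either $X^1_{\tau_k}\ge L_k/3$, or $X^1_t\le-L_k/3$ for some $t\le\tau_k$. We claim that a large $k$ is good with probability at least $1/2$, given the past at time $\tau_{k-1}$.

At that time, which is less than $T_k/4$, we have $|X^2|\le5w_k$. Until time $T_k$ we have $g=1$ on the lines $|y|=5w_k$ to the right of $-L_k/3$. If the walk has not met these lines by time $T_k/4$, when the earlier conveyors are gone, apply Lemma \ref{lem:hills}(e) to the next $T_k/2$ steps, as in stage 5. Up to probability $o(1)$, the walk either reaches $x\le-L_k/3$ or is held on a $k$-th conveyor by time $3T_k/4$. In the latter case it is still held there at time $T_k$, by $(*)$. With probability at least $1-\delta$ it is then carried to $X^1\ge L_k/2-w_k\ge L_k/3$, and $\tau_k=2T_k$. This proves the claim.

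By the Borel--Cantelli lemma, for all large $n$ some $k\in[n-\sqrt n,n]$ is good. By \eqref{eq:noback}, the second way of being good occurs only finitely often. So for $2T_n\le t<2T_{n+1}$,
\[
X^1_t\ge N^{n-\sqrt n}/3-t^{2/3},
\]
which exceeds $t^\alpha$ when $n$ is large. We may take $K=\epsilon^{-2}$.
\end{proof}

\section{RWCE on $\Z^d$, $d\ge3$}\label{sec:space}

To make the walk recurrent we must fetch it from arbitrarily far away and deliver it close to the origin, with a chance of success that does not depend on the distance. We do this by making it follow a moving point. The point travels along a curve of dimension two. This allows a walk which has dropped behind by a distance $r$ to catch up in time of order $r^2$, whatever $r$ is.

\begin{lem}\label{lem:curve}
There is a curve $\Gamma:[0,1]\to\R^3$ from $0$ to $e_1$, contained in the double cone $D=\{|(x_2,x_3)|\le\min(x_1,1-x_1)/10\}$, such that $c\sqrt{|s-s'|}\le|\Gamma(s)-\Gamma(s')|\le C\sqrt{|s-s'|}$.
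\end{lem}

\begin{proof}
For large $n$ take a self-avoiding path in $n^{-1}\Z^3$ from $0$ to $e_1$ with exactly $n^2$ edges, which follows the first axis outside $B(e_1/2,1/50)$. To get one, start with a planar zigzag of about $cn^2$ edges and replace alternate edges by vertical hairpins of suitable heights. The parity is right because $n^2\equiv n\pmod 2$.

The similar copies of $D$ spanned by the edges of the path lie in $D$. Nonconsecutive copies are disjoint. For points $x,y$ in consecutive copies with common tip $o$ we have $|x-y|\ge c(|x-o|+|y-o|)$. Let $\Gamma$ be the self-similar curve obtained by iterating, with time $n^{-2}$ allotted to each edge. Scaling gives the upper bound, and also the lower bound when $s'\in\{0,1\}$. For general $s,s'$, rescale until they belong to different edges. If the edges are nonconsecutive, use disjointness. If they are consecutive, use the inequality at their common tip.
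\end{proof}

A \emph{road} is a straight line in $\R^d$ divided into consecutive segments of lengths $b_j\ge1$, $j\in\Z$, with $1/2\le b_{j+1}/b_j\le2$. Given a large parameter $v$, let $\gamma:\R\to\R^d$ traverse a scaled copy of $\Gamma$ over the $j$-th segment in time $(b_j/v)^2$, entering segment $1$ at time $0$. Write $b(s)=b_j$ during that time, and $\rho(x)$ for the distance from $x$ to $\gamma(\R)$. Lemma \ref{lem:curve} gives an absolute constant $a>0$ such that
\begin{equation}\label{eq:holder}
\begin{aligned}
|\gamma(s)-\gamma(s')|&\ge a\min\big(v\sqrt{|s-s'|},\,b(s)\big),\\
|\gamma(s)-\gamma(s')|&\le a^{-1}v\sqrt{|s-s'|}\qquad\text{if }v\sqrt{|s-s'|}\le b(s)/2.
\end{aligned}
\end{equation}
Cutting time into intervals of length $(w/v)^2$, we see that for $w\le R\le cb(s)$,
\begin{equation}\label{eq:cover}
\{\rho<w\}\cap B(\gamma(s),R)\text{ is covered by }C(R/w)^2\text{ balls of radius }Cw,
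\end{equation}
with constants independent of $v$.

\begin{prop}\label{prop:escort}
For $d\ge3$ there are $v,\epsilon,\kappa>0$ and $b_*\ge2$ with the following property. Suppose a road has $b_j\ge b_*$ for all $j$, and $\sum_{j=1}^mb_j^{-d}\le1$. Then there is a landscape in which a walk started within $\kappa b_1/4$ of $\gamma(0)$ satisfies, with probability at least $1/2$,
\[
|X_t-\gamma(t)|\le b(t)\qquad\text{at all times before $\gamma$ leaves segment $m$.}
\]
\end{prop}

We need paths which run alongside the curve without touching it.

\begin{lem}\label{lem:paths}
There is $J=J(d)\ge1$ with the following property. Suppose $\rho(z)=|z-\gamma(s)|=w>0$, and $b\ge Jw$ on an interval $I$ starting at $s$. Then there is a path $\pi:I\to\R^d$ with $\pi(s)=z$, speed at most $Jv^2/w$, and
\[
\rho(\pi(u))\ge w/J,\qquad|\pi(u)-\gamma(u)|\le Jw\qquad(u\in I).
\]
\end{lem}

\begin{proof}
Rescale space and time so that $w=v=1$. By \eqref{eq:cover} and $d\ge3$, there are points $z_i$ with $\rho(z_i)\ge1$ within a bounded distance of $\gamma(s+i)$. Take $z_0=z$. It suffices to join $z_i$ to $z_{i+1}$ by a path whose length is bounded above, and whose distance from $\gamma$ is bounded below, by constants depending only on $d$.

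Translate $\gamma(s+i)$ to the origin. Both points lie in a fixed ball $B(0,R)$, and by \eqref{eq:holder} only parameters within a bounded distance of $s+i$ contribute to $\gamma(\R)\cap B(0,3R)$. If there were no such constants, the Arzel\`a--Ascoli theorem would give a limiting curve, an arc by \eqref{eq:holder}, and two points off it which cannot be joined by a polygonal path in $B(0,2R)$ avoiding it. This is impossible, since a set of topological dimension at most $d-2$ does not separate an open ball in $\R^d$ \cite[Chapter IV]{HW}.
\end{proof}

\textbf{The landscape.} Let $A=100J^2$. We let $g_t$ be the supremum of the following hills.
\begin{itemize}
\item \emph{The horn.} For each real $s>t$ put $R=\min(\sqrt{s-t},ab(s)/2)$, and take all hills of radius $R/2$ centred within $R/2$ of $\gamma(s)$. We call $B(\gamma(s),R)$ the \emph{horn ball with parameter $s$}. On its inner half, the concentric closed ball of radius $R/2$, we have $g_t=1$.
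\item \emph{The sleeves.} For each $w\in\{1,A,A^2,\dots\}$ and each $z$ with $\rho(z)=w$, choose a nearest point $\gamma(s)$. If $b(s)\ge Jw$, choose a path $\pi$ as in Lemma \ref{lem:paths}, on the largest possible interval. Take the hills of radius $w/(2J)$ centred at $\pi(u)$, for all $u\ge t-vw^2$ in this interval. Such a hill has \emph{scale} $w$ and \emph{parameter} $u$. It is supported in $\{\rho\ge w/(2J)\}\cap B(\gamma(u),2Jw)$.
\end{itemize}
Both parts decrease with $t$. The sleeves catch a walk which has dropped behind and let it move ahead into the horn, which then closes in on it. We measure progress by
\[
N_t(x)=\min_s\max\Big\{|x-\gamma(s)|,\ \sqrt{(s-t)_+},\ \sqrt{(t-s)_+/v}\Big\}.
\]
Along the walk $N=N_t(X_t)$ changes by at most $2$ in each step. Also $\rho(x)\le N_t(x)\le|x-\gamma(t)|$, and by \eqref{eq:holder},
\begin{equation}\label{eq:gauge}
|x-\gamma(t)|\le Cv^{3/2}N_t(x)\qquad\text{if }v^{3/2}N_t(x)\le b(t)/2.
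\end{equation}

\begin{lem}\label{lem:key}
Let $H=200JA$. For every $p>0$ there are $v,\Theta,\epsilon,r_0$ such that the following holds for all small enough $\kappa$. If $r=N_{t_0}(x_0)$ lies in $[r_0,\kappa b(t_0)]$, then with probability at least $1-p$ the walk started from $x_0$ at time $t_0$ reaches $N\le r/4$ within $\Theta r^2$ steps, and before $N$ exceeds $Hr$.
\end{lem}

\begin{proof}
We choose $v$ first, then $\eta$ and $\Theta$, then $\epsilon$, and finally $r_0$ and $\kappa$. Let $w$ be the power of $A$ in $[4r,4Ar)$ and put $W=10Jw$. Let $\sigma$ be the first time that $N\le r/4$ (\emph{success}) or $N\ge4W$ (\emph{escape}). Note that $5W\le Hr$.

Everything below takes place within time $O(r^2)$ of $t_0$ and distance $O(r)$ of $\gamma(t_0)$, with constants depending on $v$ and $\Theta$. By \eqref{eq:holder}, the horn ball with parameter $s$ has radius at most $|\gamma(s)-\gamma(t)|/2$, and a sleeve hill meeting this region has scale $O(r)$. So by \eqref{eq:holder} again, all hills meeting the region have parameters within $O(r^2)$ of $t_0$. For small $\kappa$ the cutoffs involving $b$ therefore play no role: horn balls have radius $\sqrt{s-t}$, the paths $\pi$ continue as long as we need them, and $|\gamma(s)-\gamma(s')|\ge av\sqrt{|s-s'|}$.

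\emph{Step 1: which hills matter.} Suppose $r/5<N=N_t(x)<5W$. If $x$ lies in the horn ball with parameter $s$, then
\begin{equation}\label{eq:horn}
N\le\sqrt{s-t}\le1.1N.
\end{equation}
The first inequality holds by definition. For the second, let $s'$ attain $N$. Then $s'-t\le N^2$ and $av\sqrt{|s-s'|}\le N+\sqrt{s-t}$, and $v$ is large.

Next let $x$ lie in the support of a sleeve hill with scale $w'$ and parameter $u$. Then $w'\le2JN<Aw$, so $w'\le w$. If $N\ge4Jw'$, the definition of $N$ forces $\sqrt{u-t}\ge N$. In that case $x$ lies in the inner half of the horn ball with parameter $u$, and the sleeve hill is redundant at $x$. So only sleeves with $N/(4J)<w'\le w$ matter, and none do if $N\ge W/2$.

By Lemma \ref{lem:regular}, the landscape along the walk before time $\sigma$ is $(r,\Lambda)$-regular with $\Lambda=\Lambda(v)$. Wherever the sleeve hills that matter are still present at the next time, they are their own successors, and $\Lambda$ can be taken independent of $v$.

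\emph{Step 2: the walk is caught.} Run an SRW $S$ from $x_0$ for $vw^2/4$ steps. With probability tending to $1$ as $v\to\infty$, it stays within $v^{2/3}w$ of $x_0$ and ends in $\{\rho\ge w\}$. Indeed, by \eqref{eq:cover} the chance of ending in that ball with $\rho<w$ is at most $Cv^{4/3-d/2}$. Stop $S$ when $\rho\ge w$ for the first time. It is then within distance $1$ of a point $z$ with $\rho(z)=w$.

Let $s_0\in[t_0-vr^2,t_0+r^2]$ attain $N_{t_0}(x_0)$. If $\gamma(s)$ is nearest to a point within $w/2$ of the stopped path, then $|s-s_0|\le Cv^{-2/3}w^2$. Hence $t-vw^2\le s\le t+w^2$ throughout these steps. It follows that the sleeve hill centred at $z$ is present throughout, and that $N\le2w$ within $w/2$ of the stopped path.

By Lemma \ref{lem:hills}(e), if $\eta$ is small then with high probability $X$ stays within $w/(8J)$ of $S$ until it is held or $\sigma$ occurs. It cannot get that close to the end of the stopped path without being held. So with probability at least $1-p/4$, within $vw^2/4$ steps and without escaping, it either succeeds or is held at a moment when $N<W$. We continue from this moment, and let $\zeta$ be the first subsequent fall.

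\emph{Step 3: $\sigma$ comes soon, and before a fall.} Suppose the walk is at $x$ at time $t<\sigma$, and some hill that matters has value at least $\eta_1>0$ there. We describe a path for Lemma \ref{lem:hills}(d). If the hill belongs to the horn ball with parameter $s$, take
\begin{equation}\label{eq:steer}
p_{t'}=\gamma(s)+\frac{s-t'}{s-t}\,(x-\gamma(s)),
\end{equation}
until $s-t'\le r^2/25$. The distance of $p_{t'}$ from the centre of the ball, relative to the radius, decreases. So $g\ge\eta_1$ on the path and $g\ge\eta_1/2$ in a tube of width $c(\eta_1)r$ around it. At the end of the tube $N\le r/5$. If the hill is a sleeve hill centred at $\pi(u)$, with scale $w'$, first take $p_{t+i}=\pi(u+2i)+x-\pi(u)$. Again $g\ge\eta_1$ along the path. As soon as $u+i-t\ge(4Jw')^2$ the path is in the inner half of a horn ball, and we continue by \eqref{eq:steer}.

By Lemma \ref{lem:hills}(b), $r^2$ steps after any time before $\zeta\wedge\sigma$, with probability at least $1/2$ either $\zeta\wedge\sigma$ has occurred or there is such a hill with $\eta_1=\eta_1(v)$. Lemma \ref{lem:hills}(d) now shows that $\zeta\wedge\sigma$ occurs in each period of $C(v)r^2$ steps with conditional probability at least $c(v)$. Choose $\Theta$ so that it occurs by time $t_0+\Theta r^2$, except with probability $p/4$. By Lemma \ref{lem:hills}(a), for small $\epsilon$ the probability that $\zeta\le\sigma\wedge(t_0+\Theta r^2)$ is at most $p/4$.

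\emph{Step 4: escape before a fall is unlikely.} In this step constants do not depend on $v$. To escape, the walk must reach $W\le N\le W+2$ at some time $t<\zeta$. We then start an \emph{attempt}. By Step 1 the walk is in a horn ball whose parameter $s$ satisfies $W^2\le s-t\le2W^2$. The attempt ends at time $\lfloor s\rfloor\wedge\zeta\wedge\sigma$, or earlier if the walk leaves the ball $O=B(X_t,\sqrt v\,W)$.

During the attempt, every hill which touches the walk or its neighbours has a parameter $u$ with $|\gamma(u)-\gamma(s)|\le2\sqrt v\,W$, and so
\begin{equation}\label{eq:near}
|u-s|\le CW^2/v.
\end{equation}
This has two consequences. First, the sleeve hills that matter are not removed before time $s+1$, so the regularity constant is independent of $v$. By Lemma \ref{lem:hills}(c), the walk leaves $O$ with probability at most $C/\sqrt v$. Second, at each time $t'<\zeta$ of the attempt, Step 1 gives either $N<W/2$ or $N^2\le s-t'+CW^2/v$. So there is no escape during the attempt. If it lasts until time $\lfloor s\rfloor$ without a fall, it ends with $N<W$, and escape requires a new attempt.

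Now look at time $t+W^2/4$. By Lemma \ref{lem:hills}(b),(c), with probability at least $1/2$ either the attempt has ended in a fall or a success, or the walk is within $\sqrt v\,W/2$ of $X_t$ and has $g\ge c$. In the latter case \eqref{eq:near} holds for every $u$ with $\gamma(u)$ within $W$ of the walk, so $N\ge W/2$ and the value of $g$ comes from the horn. The tube around the path \eqref{eq:steer} stays in $O$, and by \eqref{eq:near} it leads to success before time $\lfloor s\rfloor$. By Lemma \ref{lem:hills}(d), each attempt therefore ends in a fall or a success with probability at least $c$.

The expected number of attempts is thus bounded, and the probability of escape before $\zeta$ is at most $C/\sqrt v\le p/4$. Adding the four errors proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escort}]
Let $\beta=d+3$ and apply Lemma \ref{lem:key} with $p=(4H)^{-\beta}/2$. Define times $0=t_0<t_1<\cdots$ as follows, writing $n_i=N_{t_i}(X_{t_i})$. If $n_i<r_0$, let $t_{i+1}=t_i+1$. Otherwise wait until $N\le n_i/4$, or $N>Hn_i$, or $\Theta n_i^2$ steps have passed. Stop when $n_i>\kappa b(t_i)$ or $\gamma$ has left segment $m$. For small $\kappa$ and large $b_*$, the value of $b$ changes by a factor of at most $2$ between consecutive times.

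Put $Y_i=(n_i/b(t_i))^\beta$. If $n_i\ge r_0$, the conditional expectation of $Y_{i+1}$ is at most
\[
2^\beta\big(4^{-\beta}+p(2H)^\beta\big)Y_i\le Y_i.
\]
If $n_i<r_0$, then $Y_{i+1}\le(4r_0/b(t_i))^\beta$. Segment $j$ accounts for at most $b_j^2$ integer times, so these last bounds add up to at most $(4r_0)^\beta\sum_{j=1}^mb_j^{2-\beta}\le(4r_0)^\beta/b_*$. By optional stopping,
\[
\P(Y_i>\kappa^\beta\text{ for some }i)\le4^{-\beta}+(4r_0/\kappa)^\beta/b_*\le1/2
\]
for large $b_*$. Off this event $N_t(X_t)\le4H\kappa b(t)$ throughout, and \eqref{eq:gauge} finishes the proof if $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
Let $K=\epsilon^{-4}$, with $\epsilon$ from Proposition \ref{prop:escort}. For \emph{fixed} conductances in $[1,K]$ on $\Z^d$, the transition probabilities satisfy $p_n(x,y)\le Cn^{-d/2}$ and
\begin{equation}\label{eq:gauss}
p_n(x,y)+p_{n+1}(x,y)\ge cn^{-d/2}e^{-C|x-y|^2/n}\qquad(n\ge1\vee|x-y|_1),
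\end{equation}
with constants depending only on $d$ and $K$; see \cite{Del} and \cite[Chapter 6]{Bar}. Summing over $n$ shows that such a walk hits $0$ from $x\ne0$ with probability at least $c|x|^{2-d}$.

Choose unit vectors $\xi_1,\xi_2,\dots$ greedily, so that $|\xi_n-\xi_k|\ge cn^{-1/(d-1)}$ for $k<n$. Put $\lambda_n=\lambda n^{1/(d-2)}$ and
\[
U_n=\bigcup_{u\ge\lambda_n}B(u\xi_n,3u^{1/d}).
\]
For large $\lambda$ these sets are disjoint. Indeed, a common point of $U_k$ and $U_n$, $k<n$, would give $|\xi_n-\xi_k|\le C\lambda_n^{-(d-1)/d}$, whereas $\frac{d-1}{d(d-2)}\ge\frac1{d-1}$.

Start with all conductances equal to $K$ and proceed in rounds. For round $n$ choose $R$, a power of two times $b_*$, much larger than $\lambda_n$, the time elapsed, and the distance from the origin of every edge changed so far. The round has four parts. The two roads in it are extended in both directions by segments of constant length.
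\begin{enumerate}
\item Change nothing for $R^2$ steps.
\item Take the road with segments $R,R/2,\dots,b_*$ which leads inwards along the ray through $\xi_n$ and ends at $10R\xi_n$. Run the environment of Proposition \ref{prop:escort}, multiplied by $\epsilon^{-4}$, on the edges in the annulus $\{8R\le|x|\le14R\}$.
\item Take the road along the same ray with division points $u_j\xi_n$, where $u_0=10R$ and $u_{j+1}=u_j-u_j^{1/d}$, ending at the first $u_m\le2\lambda_n$. For large $\lambda$ it satisfies the hypotheses of the proposition, since $\sum_j b_j^{-d}\le C\int_\lambda^\infty u^{-1-1/d}\,du$. Run its environment, multiplied by $\epsilon^{-2}$, on the edges in $U_n\cap B(0,14R)$.
\item Change nothing, for long enough that a walk starting anywhere in $B(0,3\lambda_n)$ visits $0$ with probability at least $c\lambda_n^{2-d}$.
\end{enumerate}
Part 2 uses values in $[\epsilon^{-2},\epsilon^{-4}]$ on untouched edges. Part 3 uses values in $[1,\epsilon^{-2}]$ on edges which no earlier part 3 has touched. So the environment is decreasing, with values in $[1,K]$.

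Fix the starting point and condition on the past at the start of a late round $n$. The walk is in $B(0,R)$. By \eqref{eq:gauss}, with probability at least $c$ it ends part 1 within $\kappa R/4$ of the entrance of the first road. With probability at least $1/2$ it then follows that road, seeing only edges of the annulus, and ends within $2b_*$ of $10R\xi_n$. As $R$ is large, this is an admissible start for the second road. With probability at least $1/2$ it follows that road, seeing only edges used in part 3, into $B(0,3\lambda_n)$.

So round $n$ contains a visit to $0$ with conditional probability at least $c/n$. By the conditional Borel--Cantelli lemma, $0$ is almost surely visited infinitely often. Every step has probability at least $1/(2dK)$, so the same holds for every vertex.
\end{proof}

\section{RWCE with small variation}\label{sec:small}

We now prove Theorem \ref{thm:small} by comparing the walk with SRW. The usual parabolic energy involves half a derivative in time, and multiplication by a function of bounded variation just fails to be bounded in that norm. We therefore lower all orders of time regularity by a quarter.

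Condition \eqref{eq:var} is preserved by shifts in space and time, so assume $X_0=0$. Let $u_t(x)=\P(X_t=x)/\sum_yC_t(x,y)$. To deal with parity, put $U_n(x)=u_{2n}(x)$ at even sites and $U_n(x)=u_{2n+1}(x)$ at odd sites. For a sequence of functions $V_n$, $n\ge0$, an even site $x$ and $y\sim x$, define
\begin{align*}
(JV)_n(x,y)&=-(JV)_n(y,x)=C_{2n}(x,y)V_n(x)-C_{2n+1}(x,y)V_n(y),\\
(MV)_n(x)&=\sum_{y\sim x}C_{2n+1}(x,y)V_n(y),
\end{align*}
and let $MV=0$ at odd sites. Write $\dv F(x)=\sum_{y\sim x}F(x,y)$, and identify each sequence with its generating function in $z$. Since $(MU)_n$ is the law of $X_{2n+2}$, conservation of probability reads
\[
\cL U:=\dv JU+(1-z)MU=\delta_0.
\]
A bar marks the same objects for SRW. Thus $\bar\cL=2d\big(1-P+(1-z)1_{\rm even}P\big)$.

Fix $T\ge2$, and put $R=\sqrt T$ and $\lambda=1-1/T$. On the circle $|z|=\lambda$ let $\mu=|1-z|^{1/2}$, so that $1/R\le\mu\le2$, and define
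\[
\|f\|_\pm^2=\int_{|z|=\lambda}\mu^{\pm1}|f(z)|^2\,|dz|.
\]
For functions which also depend on a site or an edge, $\|\cdot\|_{q,\pm}$ is the $\ell^q$ norm of these norms. Put
\[
[V]_q=\|\nabla V\|_{q,-}+\|V\|_{q,+}.
\]
Constants below depend only on $d$ and $q$, and not on $T$.

\begin{lem}\label{lem:CZ}
Let $1<q<\infty$ and $[V]_q<\infty$.
\begin{enumerate}
\item[(a)] If $\bar\cL V=\dv F+(1-z)G$, then $[V]_q\le C(\|F\|_{q,-}+\|G\|_{q,+})$.
\item[(b)] $\|(J-\bar J)V\|_{q,-}\le C\theta[V]_q$ and $\|(M-\bar M)V\|_{q,\pm}\le C\theta\|V\|_{q,\pm}$.
\end{enumerate}
Consequently, for small $\theta$, (a) also holds with $\cL$ in place of $\bar\cL$.
\end{lem}

\begin{proof}
(a) Solving $\bar\cL V=2df$ on even and odd sites gives
\[
V=Qf-Q'(1_{\rm even}Pf),\qquad Q=\frac{1+P}{1-zP^2},\qquad Q'=\frac{1-z}{1-zP^2}.
\]
The symbol of $P$ is $p(\xi)=d^{-1}\sum_i\cos\xi_i$. Let $s(\xi)$ be the distance in the torus from $\xi$ to the two points $0$ and $(\pi,\dots,\pi)$. Then
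\[
|1-zp^2|\ge c(|1-z|+1-p^2)\ge c(\mu^2+s^2),
\]
and $1+p$ vanishes to second order at the second point. It follows that the symbols of $\nabla Q\dv$, $\mu\nabla Q$, $\mu Q\dv$, $\mu^2Q$ and $Q'$ have $k$-th derivatives bounded by $C_ks^{-k}$ for every $k\ge0$, uniformly in $z$.

By Mikhlin's theorem for Hilbert space valued functions, such symbols define bounded operators on $\ell^q(\Z^d;L^2(\mu^{-1}|dz|))$. Here one separates the two singular points by a partition of unity, applies the theorem in $\R^d$ \cite[II.5 and IV.3]{St}, and transfers to $\Z^d$ by \cite[Section 2]{MSW}. Since $\|f\|_+=\|\mu f\|_-$, this bounds $[Qf]_q$ as required. The other term contributes at most $C\|f\|_{q,-}\le C(\|F\|_{q,-}+\|G\|_{q,+})$, because $\nabla$, $\dv$ and $\mu$ are bounded.

(b) For $z=\lambda e^{i\omega}$, $|\omega|\le\pi$, the weights $\mu^{\pm1}$ are comparable to $(|\omega|+1/T)^{\pm1/2}$. They therefore satisfy Muckenhoupt's $A_2$ condition uniformly in $T$. So the Riesz projection is bounded in $\|\cdot\|_\pm$ \cite{HMW}, and hence so is multiplication of the coefficients by $1_{\{n\ge k\}}$, uniformly in $k$. Summing over $k$, multiplication by a sequence $a_n$ has norm at most $C(|a_0|+\sum_n|a_{n+1}-a_n|)$. This handles $M-\bar M$, and also the first term in
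\[
((J-\bar J)V)_n(x,y)=(C_{2n+1}-1)(V_n(x)-V_n(y))+(C_{2n}-C_{2n+1})V_n(x).
\]
For the second term, $\int\mu^{-1}|dz|\le C$ gives $\lambda^n|V_n(x)|\le C\|V(x)\|_+$ and $\|z^n\|_-\le C\lambda^n$. Now use $\sum_n|C_{2n}-C_{2n+1}|\le\theta$.
\end{proof}

\begin{lem}\label{lem:green}
Let $m=4d-2$ and $\omega_T(n)=T^{-m}\binom nm\lambda^{2n}$. For small $\theta$ and all $x$,
\[
\sum_n\omega_T(n)U_n(x)\le CT^{1-d/2},\qquad\Big|\sum_n\omega_T(n)\big(U_n(x)-\bar U_n(x)\big)\Big|\le C\theta T^{1-d/2}.
\]
\end{lem}

\begin{proof}
Define $q_k$ by $1/q_k=1-(k+1)/(4d)$, so that $q_{m+1}=\infty$. For $\ell\ge1/2$, spreading a unit mass through dyadic cubes gives a decomposition $\delta_0=\dv F^\ell+G^\ell$, where both terms are supported within $C\ell$ of the origin, $|F^\ell|\le C(1+|x|)^{1-d}$ and $|G^\ell|\le C\ell^{-d}$. We use it twice.

First take $\ell=R$. Then $\|F^R\|_{q_0}\le CR^{3/4}$ and $\|G^R\|_{q_0}\le CR^{-1/4}$. Convolving with $V$, and using Young's inequality and $\|\cdot\|_-\le R\|\cdot\|_+$, we get
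\begin{equation}\label{eq:sobolev}
\|V\|_{q_{k+1},-}\le CR^{3/4}[V]_{q_k}\qquad(0\le k\le m).
\end{equation}
Next take $\ell=1/\mu$, and write $\delta_0=\dv F+(1-z)G$ with $F=F^{1/\mu}$ and $G=G^{1/\mu}/(1-z)$. At $x$ only the arc $\{\mu\le C/(1+|x|)\}$ contributes. Integrating over it bounds both $\|F\|_-$ and $\|G\|_+$ at $x$ by $C(1+|x|)^{1/2-d}1_{\{|x|\le CR\}}$. So Lemma \ref{lem:CZ} gives $[U]_{q_0}\le CR^{1/4}$.

Put $U^k_n=\binom nkU_n$. All norms of $U^k$ are finite, since $U_n$ is bounded and supported in $\{|x|\le2n+1\}$. Pascal's rule gives $\cL U^k=zMU^{k-1}$ for $k\ge1$. Since $\|f/(1-z)\|_+\le R\|f\|_-$, Lemma \ref{lem:CZ} and \eqref{eq:sobolev} yield, by induction,
\[
[U^k]_{q_k}\le CR^{(1+7k)/4}\qquad(0\le k\le m).
\]
The difference $D^k=U^k-\bar U^k$ satisfies
\[
\bar\cL D^k=-(\cL-\bar\cL)U^k+z(M-\bar M)U^{k-1}+z\bar MD^{k-1},
\]
where the last two terms are absent for $k=0$. The same induction gives $[D^k]_{q_k}\le C\theta R^{(1+7k)/4}$.

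Finally, Cauchy's formula and Cauchy--Schwarz give, for our generating functions,
\[
|f(\lambda^2)|\le C\int\mu^{-2}|f|\,|dz|\le CR^{1/2}\|f\|_-.
\]
Combining this with \eqref{eq:sobolev} for $k=m$, the value of $U^m(x)$ at $z=\lambda^2$ is at most $CR^{3/2+7m/4}=CT^{m+1-d/2}$. That of $D^m(x)$ obeys the same bound with an extra factor $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
For $T\ge2m$ we have $\omega_T\ge c$ on $[T,2T]$. So by Lemma \ref{lem:green}, $\sum_{T\le n\le2T}U_n(x)\le CT^{1-d/2}$. If $d\ge3$, summing over dyadic $T$ shows that the expected number of visits to $x$ is finite.

Let $d=2$. The same sum shows that, from any time and place, the expected number of visits to $x$ in the next $N$ steps is at most $C\log N$. By the local central limit theorem there is an absolute $c_0>0$ with $\sum_n\omega_T(n)\bar U_n(x)\ge c_0$ for all $T\ge T_0(x)$. If $\theta$ is small, Lemma \ref{lem:green} gives the same for $U$, with $c_0/2$. Sum this over dyadic $T\in[T_0(x),\sqrt N]$. The total weight given to each $n$ is bounded, and the total weight given to all $n>N/3$ tends to $0$. Hence the expected number of visits to $x$ in $N$ steps is at least $c\log N$ for large $N$, with $c$ independent of $x$.

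Applying the Markov property at the first visit, we conclude that $x$ is visited with probability at least $c/C$. This holds from every starting time and place. By L\'evy's zero-one law, $x$ is almost surely visited infinitely often.
\end{proof}

\section{Some open problems}\label{sec:open}

Our constructions need a very large $K$, and Theorem \ref{thm:small} needs $K$ very close to $1$. The adaptive example of \cite{ABGK} has $K=2$.

\begin{question}
What is the critical ratio $K_d$? Is $K_2>2$? How does $K_d$ behave as $d\to\infty$?
\end{question}

In our proof of Theorem \ref{thm:plane} the ratio $K$ tends to infinity as $\alpha\to1$.

\begin{question}
Can the walk in a deterministic decreasing environment on $\Z^d$, with conductances in a fixed interval $[1,K]$, have positive speed?
\end{question}

\small
\begin{thebibliography}{99}
\bibitem{ABGK} G.~Amir, I.~Benjamini, O.~Gurel-Gurevich and G.~Kozma. Random walk in changing environment. \emph{Stochastic Process. Appl.} 130 (2020), 7463--7482. arXiv:1504.04870.
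\bibitem{As} P.~Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France} 111 (1983), 429--448.
\bibitem{Bar} M.~T.~Barlow. \emph{Random Walks and Heat Kernels on Graphs}. Cambridge University Press, 2017.
\bibitem{Del} T.~Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana} 15 (1999), 181--232.
\bibitem{DD} T.~Delmotte and J.-D.~Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. \emph{Probab. Theory Related Fields} 133 (2005), 358--390.
\bibitem{DHMP} A.~Dembo, R.~Huang, B.~Morris and Y.~Peres. Transience in growing subgraphs via evolving sets. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 1164--1180.
\bibitem{DHS} A.~Dembo, R.~Huang and V.~Sidoravicius. Walking within growing domains: recurrence versus transience. \emph{Electron. J. Probab.} 19 (2014), no.~106.
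\bibitem{DHZ} A.~Dembo, R.~Huang and T.~Zheng. Random walks among time increasing conductances: heat kernel estimates. arXiv:1705.07534.
\bibitem{Gacs} P.~G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32 (1986), 15--78.
\bibitem{HK} R.~Huang and T.~Kumagai. Stability and instability of Gaussian heat kernel estimates for random walks among time-dependent conductances. arXiv:1506.02193.
\bibitem{HMW} R.~Hunt, B.~Muckenhoupt and R.~Wheeden. Weighted norm inequalities for the conjugate function and Hilbert transform. \emph{Trans. Amer. Math. Soc.} 176 (1973), 227--251.
\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension Theory}. Princeton University Press, 1941.
\bibitem{Kap} S.~Kaplan. Abstract boundary value problems for linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966), 395--419.
\bibitem{LP} R.~Li and J.~Park. Recurrence and transience of random walks in monotonically changing environments. arXiv:2609.28848.
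\bibitem{MSW} A.~Magyar, E.~M.~Stein and S.~Wainger. Discrete analogues in harmonic analysis: spherical averages. \emph{Ann. of Math.} 155 (2002), 189--208.
\bibitem{Mey} N.~G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 189--206.
\bibitem{Mou} N.~A.~Moumeni. Recurrence and transience of random walks: non-decreasing conductances and growing domains. arXiv:2611.15999.
\bibitem{PR} B.~Park and S.~Ray. Random walk in slowly changing environments. arXiv:2406.14914.
\bibitem{St} E.~M.~Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.
\end{thebibliography}

\end{document}
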